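# Random waves in high dimension: the Nazarov–Sodin constant and the giant nodal component

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the high-dimensional asymptotics of the Nazarov–Sodin constant, the density of nodal domains of the monochromatic random wave on $\mathbb R^n$. It equals $\exp(-(e/2)^{n+O(n^{1/3})})$. For all large $n$ we also prove that a random spherical harmonic on $S^n$ has exactly one giant nodal hypersurface and exactly two giant nodal domains. For Kostlan polynomials the corresponding constant is far larger, $3^{-n^2/4+o(n^2)}$. The proofs use a mechanism from spin glass complexity: the Hessian is a shifted GOE matrix, which ties its index to the height of the field.

## 1. Introduction

Let $\sigma$ be the uniform probability measure on $S^{n-1}$, and let $\omega_n$ be the volume of the unit ball. The *monochromatic random wave* is the centred Gaussian field $F$ on $\mathbb R^n$ with covariance
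$$K(|x-y|)=\int e^{i(x-y)\cdot\xi}\,d\sigma(\xi).$$
It solves $\Delta F+F=0$. Let $N(L)$ count its nodal domains contained in $B(0,L)$. Nazarov and Sodin [NS1, NS2] proved that
$$\nu_n=\lim_{L\to\infty}\frac{\mathbb E N(L)}{\omega_nL^n}$$
exists and is positive. They also proved that a Gaussian spherical harmonic of degree $\ell\to\infty$ on $S^n$ typically has $(\nu_n+o(1))|S^n|\ell^n$ nodal domains.

Define $\kappa_n$ in the same way for the Bargmann–Fock field, whose covariance is $e^{-|x-y|^2/2}$. A Kostlan hypersurface of degree $d\to\infty$ in $\mathbb{RP}^n$ has on average $(\kappa_n+o(1))|\mathbb{RP}^n|d^{n/2}$ components [NS2].

### Previous results

**The constants.** They are not known explicitly for any $n\ge2$ [SW]. For Kostlan polynomials, Gayet and Welschinger [GW1, GW2] proved, up to normalization,
$$\exp(-2e^{70n})\le\kappa_n\le\exp(-cn^2).$$
They obtained analogous estimates for sums of eigenfunctions [GW3, GW4]. Fyodorov, Lerario and Lundberg [FLL] gave upper bounds for invariant ensembles by counting extrema.

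To my knowledge, all previous upper bounds, including those available for $\nu_n$, come from the Faber–Krahn inequality or from first-moment counts of critical points. None is smaller than $\exp(-n^{O(1)})$. Thus it was open whether $\log(1/\nu_n)$ and $\log(1/\kappa_n)$ grow polynomially or exponentially.

**Giant components.** Sarnak conjectured, with support from simulations by Barnett, that the nodal set of $F$ percolates for $n\ge3$; see [DRRV]. On the sphere, the conjecture is that there is one giant nodal component and that all others are small; see [JZ, MW].

- For the Bargmann–Fock field and related fields, Duminil-Copin, Rivera, Rodriguez and Vanneuville [DRRV] proved existence of an unbounded nodal hypersurface. Severo [Se] proved uniqueness.
- For $F$ with $n$ large, Rivera proved existence at levels near zero, even within a three-dimensional subspace. The theorem is stated in [DRRV, §1.2].
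- Jung and Zelditch [JZ] treated the different ensemble of equivariant harmonics on $S^3$. Muirhead and Wigman [MW] treated excursion sets on $S^2$.

I know of no proof, in any dimension $n\ge 3$, of uniqueness for $F$ or of the conjecture on the sphere.

### New results

Throughout, $n\ge n_0$, where $n_0$ is a sufficiently large absolute constant. The letters $c,C$ denote positive absolute constants. Let $\theta_n$ be the probability that the nodal domain of $F$ containing the origin is bounded.

**Theorem 1.** For both $p_n=\nu_n$ and $p_n=\theta_n$,
$$(e/2)^n e^{-Cn^{1/3}}\le\log(1/p_n)\le(e/2)^n e^{Cn^{1/3}}.$$

The same bounds follow for the normalized constant $\beta_{n,1}=(2\pi)^n\nu_n/\omega_n$ of [SW].

**Theorem 2.** Fix a level $u$ with $|u|\le\sqrt n/5$.

(a) On $\mathbb R^n$, each of $\{F>u\}$, $\{F<u\}$ and $\{F=u\}$ almost surely has exactly one unbounded component. For $L\ge8n^{21}$, the probability that a bounded component of diameter greater than $L$ meets the unit ball is at most $\exp(-(L/n^{21})^{1/10})$.

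(b) Let $F$ be the unit-variance Gaussian spherical harmonic of degree $\ell\ge\ell_0(n)$ on the unit sphere $S^n$. Put $r_\ell=10n^{21}(2\log\ell)^{10}/\ell$. With probability at least $1-\ell^{-n}$, each of the three sets has one component that meets every ball of radius $r_\ell$, and all its other components have diameter at most $r_\ell$.

**Theorem 3.** $\log\kappa_n=-\left(\tfrac14\log3+o(1)\right)n^2$.

In Theorem 3 the new part is the lower bound. Theorem 2 does not cover small dimensions such as $n=3$, and I have not computed $n_0$.

### Method

Auffinger and Ben Arous [AB, Lemma 1], following [Fy, ABC], use the fact that the Hessian of an isotropic Gaussian field is a GOE matrix shifted by the height, up to an independent scalar term. They deduce that critical points of bounded index are confined to extreme heights.

We apply this to all points, critical or not. At moderate height, the Hessian has several eigenvalues of each sign outside a very sparse set of *bad* points. Morse theory then makes the excursion sets locally connected away from bad points. A bounded nodal domain, on the other hand, must contain a large volume of bad points. The probability of that event gives the constant $e/2$.

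We also use the Alexandrov–Bakelman–Pucci contact-set method, as in Cabré's proof of the isoperimetric inequality [Ca], the Agmon–Hörmander estimate [AH], the tree renormalization of Sznitman and Ráth [Sz, Ra], and the barrier method of [NS1].

## 2. Good and bad points

We treat two spaces $X$ together. One is $\mathbb R^n$, for which we set $\rho=\infty$. The other is the $n$-sphere of radius $\rho=\sqrt{\ell(\ell+n-1)}$, with $\ell\ge n$, carrying the unit-variance Gaussian harmonic of degree $\ell$. There $\ell\le\rho\le2\ell$. In both cases $\Delta F+F=0$.

We use three standard facts.

* **Packing.** A ball of radius $r$ in $X$ contains at most $(1+2r/t)^n$ points at mutual distances at least $t$.
* **Gaussian concentration.** If a functional $Z$ of a Gaussian field is $\Lambda$-Lipschitz in the Cameron–Martin norm, then $\mathbb P(\pm(Z-\mathbb EZ)\ge t)\le e^{-t^2/(2\Lambda^2)}$.
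* **Dudley's inequality.** Suppose a continuous centred process on a ball of radius $r\ge1$ has sub-Gaussian increments with $\|Z_x-Z_y\|_{\psi_2}\le C\min(1,n\,d(x,y))$. Then, by the packing bound,
$$\mathbb E\sup_{x,y}|Z_x-Z_y|\le C'\sqrt{n\log(nr)}.\tag{1}$$

Let $H=\nabla^2F+(F/n)I$ be the traceless part of the Hessian. In an orthonormal frame at $x$, set
$$J(x)=\big(\sqrt n\,\nabla F(x),\ H(x)/s\big),\qquad s^2=\frac{2(1-n/\rho^2)}{n(n+2)}\ge\frac1{n^2}.$$
Then $J(x)$ is a standard Gaussian vector in $\mathbb R^n\oplus\mathrm{Sym}_0(n)$, where traceless symmetric matrices carry the Frobenius norm. Indeed, the two summands are inequivalent irreducible representations of $O(n)$. By isotropy, the covariance is therefore block diagonal and scalar on each. The two scalars are determined by $\mathbb E|\nabla F|^2=1$ and by Bochner's formula $\mathbb E|\nabla^2F|^2=1-(n-1)/\rho^2$. The total dimension is at most $n^2$.

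Order eigenvalues as $\lambda_1\ge\lambda_2\ge\cdots$. Put $\tau=n^{2/3}$ and
$$\mathcal B=\{(g,A):\ |g|\ge\tau,\ \text{or }\lambda_3(A)\le\sqrt n/2,\ \text{or }\lambda_3(-A)\le\sqrt n/2\}.$$
Let $\delta(x)=\operatorname{dist}(J(x),\mathcal B)$. This does not depend on the frame and is unchanged by $F\mapsto-F$. Call $x$ **bad** if $\delta(x)=0$, and **good** otherwise. At a good point,
$$|\nabla F|<n^{1/6},\qquad\lambda_3(\pm H)>\frac1{2\sqrt n}.\tag{2}$$

**Lemma 4.** For every $x$, we have $\mathbb E\inf_{y\in B(x,n^{22})}\delta(y)\ge\tau/2$.

*Proof.* Write $J(x)=(g,A)$. The matrix $A$ is the traceless part of a GOE matrix, and the spectral distribution of $A/\sqrt n$ tends to the semicircle law on $[-\sqrt2,\sqrt2]$. So with probability $1-o(1)$, we have $|g|\le2\sqrt n$, and $A$ has at least $cn$ eigenvalues above $\sqrt n$ and at least $cn$ below $-\sqrt n$.

On this event, the Hoffman–Wielandt inequality gives $|A-A'|^2\ge(cn-2)n/4>\tau^2$ whenever $\lambda_3(A')$ or $\lambda_3(-A')$ is at most $\sqrt n/2$. Thus $\delta(x)\ge\tau-2\sqrt n$ on this event, and $\mathbb E\delta(x)\ge3\tau/4$.

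Let $T_t$ be the translations or rotations along a unit-speed geodesic. For any fixed derivative $\partial$ at a point,
$$t\mapsto\partial(F\circ T_t)\ \text{ is stationary, with spectrum in }[-1,1].\tag{3}$$
On $\mathbb R^n$ this is immediate. On the sphere, the function is a trigonometric polynomial of degree at most $\ell$ in $t/\rho$.

Using frames transported by $T_t$, we get $\mathbb E|J(x)-J(y)|^2\le n^2d(x,y)^2$. Hence $\|\delta(x)-\delta(y)\|_{\psi_2}\le Cn\,d(x,y)$. Also $\|\delta(x)-\mathbb E\delta(x)\|_{\psi_2}\le C$ by concentration, and $\mathbb E\delta(x)$ is independent of $x$. So (1) applies, and the expected infimum is at least $3\tau/4-C\sqrt{n\log n}\ge\tau/2$. ∎

## 3. Proof of Theorem 1

In this section $X=\mathbb R^n$. Put
$$r=n^3,\qquad V=\omega_n(n/2)^ne^{-73n^{1/3}}.$$

### 3.1. A bounded domain contains many bad points

**Lemma 5.** Every bounded nodal domain $D$ contains a point $x_D$ such that the bad points in $D\cap B(x_D,r-1)$ have volume at least $V$.

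*Proof.* We may assume $F>0$ on $D$. The function $v=-\log F$ tends to $+\infty$ at $\partial D$ and satisfies
$$\Delta v=1+|\nabla v|^2.$$
Set
$$\eta=4n^{-1/3},\qquad\varepsilon=n^{-2},\qquad S=\operatorname{diag}(1,\dots,1,\eta),\qquad q=2\eta e_n.$$
The ellipsoid $\mathcal E=\{q+Sw:|w|\le1\}$ has volume $\eta\omega_n$. Each $p\in\mathcal E$ satisfies
$$\eta^2\le|p|^2\le1+9\eta^2.\tag{4}$$

Let $x_D$ minimize $v(x)-q\cdot x$ on $D$, and translate so that $x_D=0$. Define $T(x)=\nabla v(x)+\varepsilon S^2x$ and
$$\Gamma=\{x\in D:\ |Sx|\le2/\varepsilon,\ \ \nabla v(x)\in\mathcal E,\ \ \nabla^2v(x)+\varepsilon S^2\succeq0\}.$$
Then $\Gamma\subset B(0,r-1)$, since $2/(\varepsilon\eta)<r-1$.

*The image $T(\Gamma)$ contains $\mathcal E$.* Given $|w|\le1$, let $x\in D$ minimize
$$v(x)-q\cdot x+\tfrac\varepsilon2|Sx|^2-w\cdot Sx.$$
Then $T(x)=q+Sw$ and $DT(x)\succeq0$. Comparing with the value at $0$, and using the choice of $x_D$, gives $\frac\varepsilon2|Sx|^2\le w\cdot Sx$. This implies both $|Sx|\le2/\varepsilon$ and $|w-\varepsilon Sx|\le|w|\le1$. Hence $\nabla v(x)=q+S(w-\varepsilon Sx)\in\mathcal E$, and $x\in\Gamma$.

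*The volume of $\Gamma$.* On $\Gamma$, the matrix $DT$ is positive semidefinite, with trace at most $2+9\eta^2+1/n$ by (4). The area formula and the arithmetic–geometric mean inequality give
$$\eta\omega_n\le\int_\Gamma\det DT\le|\Gamma|\Big(\frac{2+9\eta^2+1/n}{n}\Big)^n\le|\Gamma|\,(2/n)^ne^{72n^{1/3}+1/2}.$$
Thus $|\Gamma|\ge V$.

*Every point of $\Gamma$ is bad.* On $\Gamma$,
$$\nabla^2F=F(\nabla v\otimes\nabla v-\nabla^2v)\preceq F(\nabla v\otimes\nabla v+\varepsilon I).$$
Also $F\le|\nabla F|/\eta$ by (4). Since $\nabla v\otimes\nabla v$ has rank one,
$$\lambda_2(H)\le(\varepsilon+1/n)F\le\frac{2|\nabla F|}{\eta n}=\frac{|\nabla F|}{2n^{2/3}}.$$
This is incompatible with (2). ∎

### 3.2. Many bad points are unlikely

Let $E_y$ be the event that the bad points in $B(y,r)$ have volume at least $V$.

**Lemma 6.** $\mathbb P(E_y)\le\exp\big(-(e/2)^ne^{-74n^{1/3}}\big)$.

*Proof.* Take $y=0$ and $B=B(0,r)$. The Cameron–Martin space consists of the real functions
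$$h(x)=\int g(\xi)e^{ix\cdot\xi}\,d\sigma(\xi),$$
with norm $\|g\|=\|g\|_{L^2(\sigma)}$. We first show that, for any complex $g\in L^2(\sigma)$,
$$\int_B|h|^2\le r\sqrt n\,\frac{(2\pi)^n}{\omega_n}\|g\|^2.\tag{5}$$

Partition the sphere into $2n$ pieces $P$, on each of which one signed coordinate $\pm\xi_j$ is at least $n^{-1/2}$. Such a piece is a graph over the remaining coordinates $\xi'$, with $d\sigma=d\xi'/(n\omega_n|\xi_j|)$. Let $h_P$ be its contribution to $h$. For fixed $x_j$, Plancherel's theorem gives
$$\int_{\mathbb R^{n-1}}|h_P|^2dx'=\frac{(2\pi)^{n-1}}{n\omega_n}\int_P\frac{|g|^2}{|\xi_j|}\,d\sigma.$$
Integrating over $|x_j|\le r$ and using $|h|^2\le2n\sum_P|h_P|^2$ proves (5).

Let $J_h$ be formed from $h$ as $J$ is from $F$. It is obtained by multiplying $g$ by the vector $(i\sqrt n\,\xi,\ (I/n-\xi\otimes\xi)/s)$, whose squared norm is at most $n^2$. Applying (5) to each coordinate gives
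$$\int_B|J_h|^2\le\Lambda^2\|g\|^2,\qquad\Lambda^2=n^6(2\pi)^n/\omega_n.$$
Consequently the functional
$$Y=\|(1-\delta)_+\|_{L^2(B)}$$
is $\Lambda$-Lipschitz. By Lemma 4 and concentration at a single point,
$$\mathbb EY^2\le|B|\,\mathbb P(\delta(0)<1)\le\omega_nn^{3n}e^{-\tau^2/9}\le1.$$
On $E_0$ we have $Y\ge\sqrt V\ge2$. Concentration therefore gives $\mathbb P(E_0)\le\exp(-V/(8\Lambda^2))$. Finally, Stirling's formula gives $\omega_n^2\sim(2\pi e/n)^n/(\pi n)$, so
$$\frac V{\Lambda^2}=n^{-6}\omega_n^2\Big(\frac n{4\pi}\Big)^ne^{-73n^{1/3}}\sim\frac{(e/2)^ne^{-73n^{1/3}}}{\pi n^7}.\qquad∎$$

### 3.3. Upper bounds for $\nu_n$ and $\theta_n$

Nodal domains are disjoint. By Lemma 5, the ball $B(y,1)$ therefore contains at most $\omega_nr^n/V$ of the points $x_D$, and it contains none unless $E_y$ occurs. Integrating this over $y\in B(0,L+1)$ yields
$$\mathbb EN(L)\le(L+1)^n\,\frac{\omega_nr^n}V\,\mathbb P(E_0).\tag{6}$$
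Letting $L\to\infty$ gives $\nu_n\le n^{3n}\mathbb P(E_0)$.

For $\theta_n$, take $L=2^{11n}$ and use Theorem 2(a), whose proof does not depend on this section. We get
$$\theta_n\le\mathbb EN(L)+e^{-2^n}\le e^{Cn^2}\mathbb P(E_0)+e^{-2^n}.$$
Lemma 6 now gives the required upper bounds for both $\nu_n$ and $\theta_n$.

### 3.4. Lower bounds for $\nu_n$ and $\theta_n$

Put $\mu=n/2-1$. Then $K(t)=\Gamma(\mu+1)(2/t)^\mu J_\mu(t)$, where in this formula $\Gamma$ and $J_\mu$ are the gamma and Bessel functions. Choose $t=\mu+3(\mu/2)^{1/3}<n$. The classical transition asymptotics [DLMF, 10.19.8] give
$$J_\mu(t)\sim(2/\mu)^{1/3}\operatorname{Ai}(-3),\qquad\operatorname{Ai}(-3)<0.$$
We have $\Gamma(\mu+1)\ge(\mu/e)^\mu$ and $(\mu/t)^\mu\ge e^{-3(\mu/2)^{1/3}}$. Therefore
$$b:=-K(t)\ge(2/e)^{n/2}e^{-Cn^{1/3}}.$$

Write $F(x)=F(0)K(|x|)+F^\perp(x)$. The field $F^\perp$ is independent of $F(0)$ and vanishes at $0$. Its increments have no larger variance than those of $F$. By (1), we have $\sup_{B(0,n)}|F^\perp|\le n$ with probability at least $1/2$.

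If in addition $F(0)>n/b$, then $F$ is positive at $0$ and negative on the sphere $|x|=t$. So the domain of the origin lies in $B(0,n)$ with probability at least
$$\tfrac12\mathbb P(F(0)>n/b)\ge e^{-n^2/b^2}.$$
Thus $\theta_n\ge e^{-n^2/b^2}$. Placing disjoint balls at the points of $2n\mathbb Z^n$ gives $\nu_n\ge(2n)^{-n}e^{-n^2/b^2}$. This proves Theorem 1. ∎

## 4. Bad points do not percolate

We return to both spaces $X$.

**Lemma 7.** If $4\le d=d(x,y)\le\rho$, then $\|\operatorname{Cov}(J(x),J(y))\|_{\rm op}\le n^4d^{-1/5}$.

*Proof.* Let $w(t)\propto(1-t^2)^{(n-3)/2}$ be the density of one coordinate under $\sigma$. The covariance of $F$ at distance $d$ is $\int e^{itd}w(t)\,dt$ on $\mathbb R^n$. On the sphere, by Laplace's formula, it is
$$\int_{-1}^1\big(\cos(d/\rho)+it\sin(d/\rho)\big)^\ell w(t)\,dt.$$
We have $\int|w'|=2w(0)\le C\sqrt n$. One integration by parts therefore bounds both covariances in absolute value by $C\sqrt n/d$, for $0<d\le3\rho/2$.

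By (3), all derivatives of $F$ along a geodesic have variance at most one. So a first or second derivative is within $t$, in $L^2(\mathbb P)$, of a difference quotient of step $t\le1$. The coefficients of this quotient have absolute sum at most $4t^{-2}$. Hence two such derivatives, at $x$ and at $y$, have covariance at most $3t+Ct^{-4}\sqrt n/d$ in absolute value. For $t=d^{-1/5}$, this is at most $C\sqrt n\,d^{-1/5}$.

Finally, consider a unit linear functional of $J$ and diagonalize its matrix part. This expresses it as a combination of such derivatives, with coefficients of absolute sum at most $\sqrt n+\sqrt n/s\le2n^{3/2}$. The operator norm is thus at most $Cn^{7/2}d^{-1/5}\le n^4d^{-1/5}$. ∎

Let $U$ be the closed set of points at distance at most $2n$ from a bad point. Put $L_k=2^{10k}n^{21}$.

**Proposition 8.** Let $x\in X$, $k\ge0$ and $10L_k\le\rho$. The probability that $\overline B(x,L_k)$ meets a component of $U$ of diameter greater than $4L_k$ is at most $\exp(-2^k\tau^2/20)$.

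*Proof.* Fix maximal $L_j$-separated sets $\mathcal N_j\subset X$. Given such a component $\mathcal C$, we build a binary tree with root $x$ at level $k$. Each vertex $z$ at level $j$ will satisfy $\mathcal C\cap\overline B(z,L_j)\ne\emptyset$.

If $j\ge1$, then by connectedness $\mathcal C$ has points at distances exactly $L_j$ and $2L_j$ from $z$. Choose the two children of $z$ in $\mathcal N_{j-1}$, within $L_{j-1}$ of these two points. The children are within $3L_j$ of $z$ and at least $L_j-2L_{j-1}$ apart. The tree has $m=2^k$ leaves. By the packing bound, at most $C^{nm}$ trees satisfy these distance constraints.

For each leaf $z_i$, the ball $B_i=\overline B(z_i,2L_0)$ contains a bad point. By induction, the balls below a vertex at level $j$ lie within $4L_j$ of that vertex. So if two leaves have their last common ancestor at level $j$, all distances between their balls are at least $L_j-10L_{j-1}\ge L_j/2$ and at most $8L_k\le\rho$.

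Now fix one admissible tree and arbitrary points $x_i\in B_i$. By Lemma 7 and the block row-sum bound, the covariance matrix of $(J(x_i))_{i\le m}$ has operator norm at most
$$1+\sum_{j\ge1}2^{j-1}n^4(L_j/2)^{-1/5}\le2.$$
Hence $\sum_i\delta(x_i)$ is $\sqrt{2m}$-Lipschitz. Taking the infimum over the $x_i$, so is
$$Z=\sum_i\inf_{B_i}\delta.$$
Lemma 4 gives $\mathbb EZ\ge m\tau/2$. Therefore $\mathbb P(Z=0)\le e^{-m\tau^2/16}$. Since $\tau^2=n^{4/3}$, a union bound over the trees finishes the proof. ∎

## 5. Proof of Theorem 2

Fix $|u|\le\sqrt n/5$. On the sphere, assume that $\ell$ is large in terms of $n$.

**Lemma 9.** Let $B=B(y,R)$ be an open ball with $n\le R\le2n$ that contains no bad point. Then $B\cap\{F>u\}$ and $B\cap\{F<u\}$ are nonempty and connected.

*Proof.* By symmetry it suffices to treat $\{F>u\}$. Write $t=d(\cdot,y)$. For small $a>0$, put
$$\chi=\frac a{R^2-t^2},\qquad\alpha=\frac{2a}{(R^2-t^2)^2},\qquad\phi=F-u-\chi.$$
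We have $\nabla\chi=\alpha\nabla(t^2/2)$, and $\nabla^2(t^2/2)\preceq I$ on both spaces. Hence $\nabla^2\chi\preceq\alpha I$ on the orthogonal complement of $\nabla(t^2/2)$. The function $\phi$ tends to $-\infty$ at $\partial B$, and its critical set is compact.

At a critical point of $\phi$, we have $\alpha t=|\nabla F|<n^{1/6}$. So $\alpha\le2n^{-5/6}$ if $t\ge R/2$. For small $a$, the same bound holds when $t<R/2$. Then also $\chi=\sqrt{a\alpha/2}\le1$.

If moreover $\phi\le1$ at this point, then $F\le u+2\le\sqrt n/4$. By (2),
$$\lambda_3(\nabla^2F)=\lambda_3(H)-F/n>\frac1{4\sqrt n}>\alpha.$$
A three-dimensional space meets a hyperplane in dimension at least two. So $\nabla^2\phi$ has at least two positive eigenvalues at every critical point with $\phi\le1$.

Take any finite, possibly empty, set $P\subset B\cap\{F>u\}$. Choose $a$ and $b\in(0,1/2)$ so small that $\phi>b$ on $P$. By a compactly supported perturbation, small in $C^2$, we can make $\phi$ a Morse function with regular value $b$ while keeping the following properties:

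- $P\subset\{\phi\ge b\}\subset\{F>u\}$;
- every critical point below level $b$ has at least two positive Hessian eigenvalues.

By Morse theory for the proper function $-\phi$, the ball $B$ is obtained from $\{\phi\ge b\}$, up to homotopy, by attaching cells of dimension at least two. Such attachments do not change the number of components. So $\{\phi\ge b\}$ is nonempty and connected. As $P$ was arbitrary, the lemma follows. ∎

**Step 1: filling the components of $U$.** Every point of $U$ lies in a closed ball of radius $2n$ contained in $U$. So the components $U_i$ form a locally finite family.

On $\mathbb R^n$, Proposition 8 with $k\to\infty$ shows that they are almost surely all bounded. On the sphere, let $k$ be the least integer with $2^k\ge\log\ell$, and cover $X$ by at most $\ell^n$ balls of radius $L_k$. With probability at least $1-\ell^{n-\tau^2/20}\ge1-\ell^{-n}$, every $U_i$ has diameter at most $4L_k$. We work on these events.

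The *exterior* of $U_i$ is the unbounded component of $X\setminus U_i$ or, on the sphere, the component with more than half the volume. Its complement is the *filling* $\widehat U_i$. The filling is compact and connected, with diameter at most $2\operatorname{diam}U_i$.

Any two fillings are nested or disjoint. Indeed, if $U_j\subset\widehat U_i$, then the exterior of $U_i$ lies in the exterior of $U_j$. If instead each of $U_i,U_j$ lies in the exterior of the other, then the connected set $\widehat U_i$ avoids $U_j$ and so lies in the exterior of $U_j$.

On $\mathbb R^n$, suppose that $\widehat U_i$ meets the unit ball and $4L_j<\operatorname{diam}U_i\le4L_{j+1}$. Then $U_i$ meets $B(0,9L_{j+1})$, which is covered by $C^n$ balls of radius $L_j$. Summing Proposition 8 over $j\ge k$ gives, for every $k\ge0$,
$$\mathbb P\big(\text{a filling of diameter}>8L_k\text{ meets }B(0,1)\big)\le e^{-2^kn}.\tag{7}$$
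By stationarity, the fillings are therefore almost surely locally finite.

In both spaces, the maximal fillings form a disjoint, locally finite family of closed sets. Let $G$ be the complement of their union. Then
$$\text{every connected set disjoint from }G\text{ lies in a single filling.}\tag{8}$$
In particular, $G$ is unbounded in $\mathbb R^n$. On the sphere, $G$ meets every ball of radius $9L_k$.

**Step 2: the two large domains.** For $y\notin U$, Lemma 9 shows that exactly one component $D_+(y)$ of $\{F>u\}$ meets $B(y,2n)$, and that this component also meets $B(y,n)$. Hence $D_+(y)$ is locally constant on $X\setminus U$. Define $D_-(y)$ likewise for $\{F<u\}$.

We use the Phragmén–Brouwer property [Wi, Ch. II]: if a closed subset of $\mathbb R^n$ or $S^n$, $n\ge2$, separates two points, then one of its components does. No $U_i$ separates two points of $G$. So $G$ lies in a single component of $X\setminus U$, and $D_\pm(y)$ take constant values $D_\pm$ on $G$.

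Every other component of $\{F\ne u\}$ avoids $G$. By (8), its closure lies in a filling.

**Step 3: the level set.** Almost surely $u$ is a regular value of $F$, by Bulinskaya's lemma. By the Jordan–Brouwer theorem, each component of $\{F=u\}$ then separates $X$ into two sides. It borders exactly one component of $\{F>u\}$ and one of $\{F<u\}$, and these lie on opposite sides.

At most one component $\Sigma$ borders both $D_+$ and $D_-$. A second would lie strictly on one side of $\Sigma$ while belonging to both closures, which is impossible.

For each $y\in G$, the function $F-u$ changes sign in $B(y,n)$. The component through any of its zeros in this ball borders both $D_+$ and $D_-$. So $\Sigma$ exists and meets $B(y,n)$ for every $y\in G$. Every other component of $\{F=u\}$ borders a domain other than $D_\pm$, and hence lies in a filling.

**Conclusion.** The sets $D_+$, $D_-$ and $\Sigma$ come within distance $n$ of every point of $G$. All other components lie in fillings.

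On $\mathbb R^n$, this proves existence and uniqueness. The tail bound follows from (7) by choosing $k$ with $8L_k\le L<8L_{k+1}$.

On the sphere, the three sets meet every ball of radius $10L_k$, and all other components have diameter at most $8L_k$. Since $10L_k/\rho\le r_\ell$, rescaling proves (b). ∎

## 6. Proof of Theorem 3

Let $f$ be the Bargmann–Fock field. Differentiating its covariance shows that $f(x)$, $\nabla f(x)$ and $W_n=\nabla^2f(x)+f(x)I$ are independent. The first two are standard Gaussian. The third is a GOE matrix with density proportional to $e^{-\operatorname{tr}W^2/4}$.

Put $P_n=\mathbb P(W_n\succ0)$. We use the known asymptotics
$$\log P_n=-\left(\tfrac14\log3+o(1)\right)n^2.\tag{9}$$
The constant was computed by Dean and Majumdar [DM]. See [BAG, BG] for the underlying rigorous log-gas asymptotics.

**Upper bound**, following [GW1]. Consider a point maximizing $x_n$ on the closure of a bounded nodal domain. There $f=\partial_1f=\dots=\partial_{n-1}f=0$, and the upper $(n-1)\times(n-1)$ block of the Hessian is semidefinite. Almost surely, distinct domains give distinct points. The Jacobian of this system has absolute value $|\partial_nf|\,|\det W_{n-1}|$. The Kac–Rice formula and Hölder's inequality give
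$$\kappa_n\le2\,\mathbb E[\det W_{n-1};\,W_{n-1}\succ0]\le n^{Cn}P_{n-1}^{1-1/n}.$$

**Lower bound.** We count shallow, nondegenerate minima. Call a critical point $x$ *admissible* if
$$-n^{-23}<f(x)<0,\qquad n^{-2}I\prec W_n\prec n^2I,\qquad\sup_{B(x,1)}\|\nabla^3f\|<n^7,$$
where the last norm is the norm of a trilinear form.

Around such a point, $\nabla^2f\succeq\frac12n^{-2}I$ on $B(x,n^{-10})$. On the boundary of this ball, $f\ge\frac14n^{-22}-n^{-23}>0$. So $x$ lies in a nodal domain inside the ball, and by strict convexity it is the only critical point of that domain. Thus $\kappa_n$ is at least the density of admissible points.

The first condition has probability at least $cn^{-23}$.

For the second, note that $\mathbb P(\|W_n\|\ge n^2-1)\le e^{-cn^4}\le P_n/2$. Translating the set $\{0\prec W\prec(n^2-1)I\}$ by $n^{-2}I$ multiplies the GOE density by at least $e^{-n}$. So the second condition has probability at least $e^{-n}P_n/2$.

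For the third, condition on $\nabla f(x)=0$ and on values of $f(x)$ and $W_n$ satisfying the first two conditions. The conditional mean of $f$ has Cameron–Martin norm $(f(x)^2+|W_n|^2/2)^{1/2}\le n^3$. Its third partial derivatives are therefore bounded everywhere by $Cn^3$. Conditioning reduces variances, so by (1) each third partial derivative of the centred remainder has expected absolute supremum at most $Cn$ on $B(x,1)$. Summing over the $n^3$ entries and applying Markov's inequality, the third condition holds with conditional probability at least $1/2$.

At an admissible point, $\det\nabla^2f\ge n^{-2n}$. The weighted Kac–Rice formula [AW, Theorem 6.4] now gives
$$\kappa_n\ge(2\pi)^{-n/2}\,\mathbb E\big[|\det\nabla^2f(0)|\,\mathbf 1_{\{0\text{ admissible}\}}\,\big|\,\nabla f(0)=0\big]\ge n^{-Cn}P_n.$$
Together with the upper bound and (9), this proves Theorem 3. ∎
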